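\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\let\epsilon=\varepsilon

\begin{document}
\title{\sc On the Hauptvermutung for causal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hauptvermutung of causal set theory predicts that two spacetimes in which the same finite partially ordered set embeds faithfully are approximately isometric. We prove this in dimension $n\geq 3$ for globally hyperbolic spacetimes of finite volume whose metrics range over families with uniform Lipschitz bounds. If counting points measures the volume of causal intervals with resolution $\nu$, then on compact sets the metrics agree, after a diffeomorphism, up to $O(\nu^{1/(n+2)})$. This rate is optimal. We also show that, without counting, the order of a sample determines the cones at a power rate, for arbitrary Lipschitz fields of cones whose extreme rays are engaged.
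\end{abstract}

\section{Introduction}
A long-standing question in relativity theory is how much of a spacetime is encoded in its causal order. In particular, one would like to know what can be read off from the order of finitely many events.

For the order of all events the answer is classical. Alexandrov \cite{A} and Zeeman \cite{Z} showed that the order-isomorphisms of Minkowski space of dimension at least three are affine. Hawking, King and McCarthy \cite{HKM} and Malament \cite{Mal} proved that, under a mild causality condition, the order of a smooth spacetime determines its conformal geometry. In 1987 Bombelli, Lee, Meyer and Sorkin \cite{BLMS} proposed a finite counterpart, now called the \emph{Hauptvermutung} of causal set theory, see \cite{Su}. Suppose that a partially ordered set embeds in two spacetimes with the same uniform density, and that both geometries vary slowly compared to the spacing of the points. Then the spacetimes should be approximately isometric.

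The limit of infinite density was treated by Bombelli and Meyer \cite{BM}. More recently, Braun \cite{Br} showed, for a large class of smooth spacetimes, that the laws of the random orders of all finite samples determine the spacetime up to isometry. He describes the Hauptvermutung as the most prominent open problem of the theory. We recall two further contributions, which we quote from memory. M\"uller \cite{Mu} gave two precise formulations of the conjecture and showed that one is false and the other true. Madsen \cite{Mad} obtained an approximate isometry with an explicit error, under curvature bounds and the extra hypothesis that longest chains reproduce proper time in both embeddings. In this paper we use only order and number, we make no assumption on curvature, and we find the optimal error.

Before stating the result we make the hypotheses precise. An order embedding $i$ of a finite partially ordered set $P$ in a spacetime $(M,g)$ is called \emph{$\nu$-faithful on $Q\subseteq M$ at density $\rho$} if
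\begin{equation}\label{faith}
\big|\rho^{-1}\#\,i^{-1}(D)-\vol_g(D)\big|\leq\sqrt{\nu\vol_g(D)}+\nu
\end{equation}
for $D=M$ and for all causal intervals $D=[x,y]$ with $x,y\in Q$. On compact sets a Poisson sprinkling satisfies this with $\nu=O(\rho^{-1}\log\rho)$, see Section 4.

Some bound on the geometry is indispensable, as the conformal factor can be changed at will in a tiny region that contains no point. On every manifold we fix a complete smooth Riemannian metric, which is used for distances, lengths and norms. A family of time-oriented Lorentzian metrics on $M$ is called \emph{bounded} if the following conditions hold.
\begin{enumerate}[(B1)]
\item It is locally equi-Lipschitz, and compact under locally uniform convergence of the metrics and their future cones.
\item For each compact $Q\subseteq M$ there is a common bound on the lengths of the causal curves, of all its members, with endpoints in $Q$.
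\item Its volume measures are dominated by one finite measure.
\end{enumerate}
A single metric forms a bounded family precisely when it is locally Lipschitz, globally hyperbolic and of finite volume. More generally, one can take all metrics with prescribed local $C^{0,1}$ bounds, with cones inside those of a fixed globally hyperbolic metric, and with volume densities between two fixed positive continuous densities of finite mass. Our main result is the following.

\begin{theorem}\label{main}
Let $\mathcal G$ and $\mathcal H$ be bounded families on manifolds $M$ and $N$ of dimension at least three, and let $Q\subseteq M$ and $Q'\subseteq N$ be compact. There are $c,\nu_0>0$ and compact sets $Q_1\subseteq M$ and $Q_1'\subseteq N$ with the following property. Suppose that $g\in\mathcal G$, $h\in\mathcal H$, $\nu\leq\nu_0$, and that $i\colon P\to(M,g)$ and $j\colon P\to(N,h)$ are $\nu$-faithful on $Q_1$ and $Q_1'$, respectively, at the same density. Then $M$ and $N$ have the same dimension $n$, and there is a diffeomorphism $F$ from an open set $U\supseteq Q$ onto an open set containing $Q'$ such that
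\[
|F^*h-g|\leq c\,\nu^{1/(n+2)}\ \text{ on }U,\qquad d\big(F(i(s)),j(s)\big)\leq c\,\nu^{2/(n+2)}\ \text{ whenever }i(s)\in U.
\]
\end{theorem}

The first estimate is optimal, see Proposition \ref{sharp}. For a Poisson sprinkling the second one says that $F$ matches the points to within much less than their mean spacing $\rho^{-1/n}$. The constants depend only on the families and the compact sets. They are not explicit, and we do not claim that they stay bounded as the total volume grows. We also do not treat dimension two.

The main difficulty is that the Lorentz group is not compact, so that the two embeddings could differ by larger and larger boosts on smaller and smaller scales. We exclude this by adapting an idea from the work of Lemmens, van Gaans and van Imhoff \cite{LGI} on the linearity of order-isomorphisms, which builds on Alexandrov \cite{A} and Noll and Sch\"affer \cite{NS}. There the increments of an order-isomorphism are transported along extreme half-lines. If an extreme ray is \emph{engaged}, that is, lies in the span of the others, then its increments are controlled by the remaining rays. In Proposition \ref{lip} we turn this into an inequality that survives both curvature and sampling.

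The argument does not need the cones to be quadratic. In Section 5 we use this to recover arbitrary Lipschitz fields of engaged cones from the order of a sample, without counting.

\section{Preliminaries}
By a \emph{cone} in $\R^n$ we mean a closed convex cone with non-empty interior that contains no line. We write $B(x,r)$ for closed Euclidean balls and $B_r=B(0,r)$. The distance $d_H(C,C')$ between two cones is the Hausdorff distance between $C\cap B_1$ and $C'\cap B_1$.

A cone is called \emph{engaged} if all its extreme rays are engaged. Lorentz cones are engaged for $n\geq3$. If $\zeta(a)=1$ for a functional $\zeta$ and
\begin{equation}\label{split}
C=\R_+a\oplus(C\cap\ker\zeta),
\end{equation}
then $C$ is not engaged, since $\R_+a$ is the only extreme ray outside $\ker\zeta$.

A point $v\in\partial C\setminus\{0\}$ is \emph{smooth} if exactly one unit functional $\xi$ in the dual cone $C^*$ vanishes at $v$. We then call $\xi$ the \emph{normal} at $v$. Smooth points are dense in $\partial C$. The normals generate the exposed rays of $C^*$, and $C^*$ is the closed convex hull of these rays, see \cite[Sections 18 and 25]{Ro}.

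\begin{lemma}\label{smooth}
Let $\xi$ be the normal at a smooth point $v$ of $C$. If $Z$ is compact and $\xi>0$ on $Z$, then $Z+\Lambda v\subseteq\inte C$ for all large $\Lambda$.
\end{lemma}
\begin{proof}
Otherwise there are $\Lambda_m\to\infty$, $z_m\in Z$ and unit $\xi_m\in C^*$ with $\xi_m(z_m+\Lambda_mv)\leq0$. Then $\xi_m(z_m)\leq0$ and $\xi_m(v)\to0$. So $\xi_m\to\xi$, which is a contradiction.
\end{proof}

The next lemma is the form in which we use engaged rays.

\begin{lemma}\label{eng}
If $C$ is engaged and $\xi_0$ is a normal, then there are normals $\xi_1,\ldots,\xi_{n-1}$ such that $\xi_0,\ldots,\xi_{n-1}$ are linearly independent and $\xi_1+\cdots+\xi_{n-1}>0$ on $C\setminus\{0\}$.
\end{lemma}
\begin{proof}
Suppose that all normals other than $\xi_0$ vanish at some $a\neq0$. Then we may assume that $\xi_0(a)=1$. Testing with the normals gives $a\in C$ and $x-\xi_0(x)a\in C$ for all $x\in C$. This is \eqref{split}, which is excluded. So we can choose a basis $\xi_1,\ldots,\xi_n$ among the normals other than $\xi_0$.

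Write $\xi_0=\sum c_i\xi_i$. As $\xi_0$ is extreme, some coefficient is negative, say $c_n<0$. Then $\xi_0,\ldots,\xi_{n-1}$ are independent. If $x\in C$ and $\xi_i(x)=0$ for $1\leq i<n$, then $0\leq\xi_0(x)=c_n\xi_n(x)\leq0$, and hence $x=0$.
\end{proof}

A \emph{cone structure} on $M$ is a field of cones $C_x\subseteq T_xM$ that is locally Lipschitz for $d_H$ in charts. A Lipschitz curve is \emph{causal} if its velocity lies in the cones almost everywhere, and a piecewise $C^1$ curve is \emph{timelike} if its velocity lies in their interiors. The resulting relations are denoted by $\leq$ and $\ll$, the corresponding futures and pasts by $J^\pm(x)$ and $I^\pm(x)$, and $[x,y]=J^+(x)\cap J^-(y)$. We refer to \cite{Mi} for background. A family of cone structures is \emph{bounded} if it satisfies (B1) and (B2). Note that (B2) excludes non-constant closed causal curves, so that $\leq$ is a partial order.

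\begin{lemma}\label{limit}
Let $C^k\to C$ in a bounded family, and let $x_k\to x$ and $y_k\to y$.
\begin{enumerate}[(i)]
\item If $x_k\leq y_k$ for $C^k$, then $x\leq y$ for $C$. If moreover $x=y$, then the connecting causal curves shrink to $x$.
\item If $x\ll y$ for $C$, then $x_k\ll y_k$ for $C^k$ when $k$ is large.
\end{enumerate}
\end{lemma}
\begin{proof}
By (B2), every subsequence of the curves in (i), parametrised with constant speed, has a uniformly convergent subsequence. The limit is causal, as the cones are closed and convex. If $x=y$, it is closed and hence constant. Assertion (ii) follows by perturbing a timelike curve.
\end{proof}

In particular, $\leq$ is closed and $\ll$ is open.

We will work in charts centred at a point, with $C^k\to C$ and $k$ large, and the order is then that of $C^k$. The letter $c$ and the symbol $O(\cdot)$ stand for constants that do not depend on $k$, or on the points and scales involved. Near the origin there are a vector $e$ and a functional $t$ with $B(e,1)\subseteq C^k_z$ and $|v|\leq t(v)$ for all $v\in C^k_z$. By Lemma \ref{limit}, a causal curve between points $x,y$ near the origin stays in the chart. So its length is at most $t(y-x)\leq c|y-x|$.

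Let $C'$ be a cone with $B(e,1)\subseteq C'$ and $d_H(C^k_z,C')\leq\delta$ for all $z\in B(x,c|y-x|)$. Then
\begin{equation}\label{freeze}
x\leq y\ \Longrightarrow\ y-x+c\delta|y-x|e\in C',\qquad\quad y-x-c\delta|y-x|e\in C'\ \Longrightarrow\ x\leq y.
\end{equation}
For the first implication one integrates the velocity of a causal curve, and for the second one uses the straight segment.

The following lemma is a quantitative version of the push-up property of Lipschitz metrics \cite{CG}.

\begin{lemma}\label{deform}
There is a constant $c$ such that the following holds for small $r$. Let $x,y,x',y'\in B_r$ with $x\leq y$, let $0\leq\lambda\leq1$, and put $b=y'-x'-(1-\lambda)(y-x)$. If $B(b,\delta)\subseteq C^k_z$ for all $z\in B_{cr}$, where
\[
\delta>cr\,(|x'-x|+|y'-y|+\lambda r),
\]
then $x'\ll y'$.
\end{lemma}
\begin{proof}
Let $\gamma\colon[0,1]\to\R^n$ be a causal curve from $x$ to $y$ with speed $O(r)$. The curve $\tilde\gamma(s)=x'+(1-\lambda)(\gamma(s)-x)+sb$ joins $x'$ to $y'$, and
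\[
\tilde\gamma(s)-\gamma(s)=(1-s)(x'-x)+s(y'-y)+\lambda\big(x+s(y-x)-\gamma(s)\big).
\]
As the cones are equi-Lipschitz, the distance from $(1-\lambda)\dot\gamma(s)$ to $C^k_{\tilde\gamma(s)}$ is at most $cr(|x'-x|+|y'-y|+\lambda r)$. So $C^k_{\tilde\gamma(s)}$ contains a ball of fixed radius about the velocity $(1-\lambda)\dot\gamma(s)+b$ of $\tilde\gamma$, for almost all $s$. A sufficiently fine polygon inscribed in $\tilde\gamma$ is then timelike.
\end{proof}

Taking $\lambda=0$ we find, for points near the origin and small $s>0$, that
\begin{equation}\label{push}
x\leq y,\quad |x'-x|\leq s,\quad |y'-y-3se|\leq s\quad\Longrightarrow\quad x'\ll y'.
\end{equation}
By applying this to short pieces of a causal curve we see that $x\leq y\ll z$ implies $x\ll z$. Thus $J^+(x)\setminus I^+(x)$ meets each timelike curve at most once, and so it has measure zero. The same statements hold with time reversed.

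\section{Uniqueness of faithful embeddings}
In this section $C^k\to C$ and $K^k\to K$ are sequences in bounded families of cone structures on $M$ and $N$, and all cones of $C$ and $K$ are engaged.

\begin{definition}
Let $f_k\colon S_k\to T_k$ be order-isomorphisms between subsets of $(M,C^k)$ and $(N,K^k)$, and let $0<\epsilon_k\to0$. We say that $(f_k)$ \emph{approximates} a homeomorphism $f\colon M\to N$ \emph{with mesh} $\epsilon_k$ if the following conditions hold.
\begin{enumerate}[(i)]
\item Each compact subset of $M$ lies within distance $O(\epsilon_k)$ of $S_k$, and likewise for $N$ and $T_k$.
\item For $x_k\in S_k$ we have $x_k\to x$ if and only if $f_k(x_k)\to f(x)$.
\end{enumerate}
\end{definition}

Our first goal is to show that such maps are bi-Lipschitz down to the scale of the mesh. We need two lemmas, which take place in a chart of $N$. Let $K_0$ be the limit cone at the origin. We write $x\to y$ if $x\leq y$ but not $x\ll y$. The first lemma transports increments along light rays.

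\begin{lemma}\label{transport}
Let $\xi$ be the normal at a smooth unit vector $v\in\partial K_0$, and let $0<\sigma\leq1$. There is $\eta>0$ such that the following holds for small $r$ and large $k$. If $x,y\in B_{3r}$ satisfy $x\to y$ and $|y-x-rv|\leq\eta r$, and if $x+\Delta\leq y+\Delta'$ with $|\Delta|,|\Delta'|\leq\eta r$, then
\[
\xi(\Delta)\leq\sigma|\Delta|+2|\Delta'|.
\]
\end{lemma}
\begin{proof}
Let $Z=\{z\in B_1\colon\xi(z)\geq\sigma\}$, and use Lemma \ref{smooth} to fix $\Lambda$ with $Z+\Lambda v\subseteq\inte K_0$. Suppose that the inequality fails. Put $m=|\Delta|+|\Delta'|$ and $w=\Delta-\Delta'$, so that $w/m\in Z$.

We apply Lemma \ref{deform} to the pair $x+\Delta\leq y+\Delta'$, with new endpoints $x,y$ and $\lambda=\Lambda m/r\leq2\Lambda\eta$. Here $b=w+\lambda(y-x-w)$, so $b/m$ lies within $3\Lambda\eta$ of $Z+\Lambda v$. For small $\eta$ we have $\lambda\leq1$, and there is a fixed $\delta_0>0$ such that $B(b,\delta_0m)\subseteq K^k_z$ for $z$ near the origin and $k$ large. The lower bound required in Lemma \ref{deform} is $O(rm)$. So $x\ll y$ when $r$ is small, contrary to $x\to y$.
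\end{proof}

The second lemma produces a point from which light rays run to several prescribed points.

\begin{lemma}\label{meet}
Let $\xi_0,\ldots,\xi_{n-1}$ be linearly independent normals at smooth unit vectors $v_0,\ldots,v_{n-1}\in\partial K_0$, and let $\eta>0$. There is $\eta'\in(0,\eta)$ such that the following holds for small $r$ and large $k$. If $|x|\leq\eta'r$ and $|z_i-r(v_0+v_i)|\leq\eta'r$ for $1\leq i<n$, then there is $q\in B(rv_0,\eta r)$ with $x\to q\to z_i$ for all $i$.
\end{lemma}
\begin{proof}
Let $\Pi=\{z\colon|\xi_i(z)|\leq1\text{ for }0\leq i<n\}$, and consider the points $q=r(v_0+\beta z)$ with $z\in\Pi$. By Lemma \ref{smooth} we can fix $\beta>0$ so small that $\beta\Pi\subseteq B_\eta$ and $v_i+\beta z\in\inte K_0$ whenever $z\in\Pi$ and $\xi_i(z)=1$. On the other hand, $\xi_i(v_i+\beta z)=-\beta$ if $\xi_i(z)=-1$.

Take $\eta'$ small, and then $r$ small and $k$ large. By \eqref{freeze}, $q\in J^+(x)$ on the face $\xi_0(z)=1$, and $q\notin J^+(x)$ on the opposite face. Similarly, $q\in J^-(z_i)$ on the face $\xi_i(z)=-1$, and $q\notin J^-(z_i)$ on the opposite face. By the Poincar\'e--Miranda theorem, the signed distances from $q$ to these $n$ closed sets have a common zero. This point lies on the boundary of each of the sets, so $x\to q\to z_i$.
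\end{proof}

We can now carry out the key step. It uses only the order.

\begin{proposition}\label{lip}
If $(f_k)$ approximates $f$ with mesh $\epsilon_k$, then on compact sets
\[
d(f_k(x),f_k(x'))\leq c\,(d(x,x')+\epsilon_k)\qquad(x,x'\in S_k)
\]
for large $k$, and the same holds for $f_k^{-1}$.
\end{proposition}
\begin{proof}
By symmetry and compactness it suffices to consider $f_k$ near a point $p$, in charts centred at $p$ and $f(p)$. Let $\epsilon=O(\epsilon_k)$ be such that $S_k$ and $T_k$ are $\epsilon$-dense there. We write $e,t$ and $e',t'$ for the data of Section 2 in the two charts, and put $\kappa=3|e|+1$ and $\kappa'=3|e'|+1$. By \eqref{push}, any two nearby points $x,x'\in S_k$ have a common upper bound in $S_k$ at distance $O(|x-x'|+\epsilon)$. So it is enough to show that $\Delta=f_k(x^+)-f_k(x)$ is $O(s)$ when
\[
x,x^+\in S_k,\qquad x\leq x^+,\qquad|x^+-x|\leq s,\qquad\epsilon\leq s\leq s_0,
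\]
where $x$ is near $p$ and $s_0$ is small and fixed.

Fix a basis consisting of normals of $K_0$. For each member $\xi_0$ of this basis choose $\xi_1,\ldots,\xi_{n-1}$ as in Lemma \ref{eng}, and let $v_0,\ldots,v_{n-1}$ be corresponding smooth unit vectors. There is $c_0>0$ such that the sum of the basis, and each of the sums $\xi_1+\cdots+\xi_{n-1}$, is at least $c_0|w|$ at all $w$ in a conic neighbourhood of $K_0$. By \eqref{freeze} this applies to $w=z'-z$ whenever $z\leq z'$ are near the origin and $k$ is large.

Let $\sigma=\min\{1,c_0/(2n)\}$. Take $\eta$ from Lemma \ref{transport} for all these normals, and take $\eta'$ from Lemma \ref{meet} applied with $\eta/3$. Fix $r$ so small that both lemmas apply and that \eqref{push} holds on $f^{-1}(B_{4r})$. We consider only $x$ with $|f_k(x)|\leq\eta'r$. This includes all points of $S_k$ in a fixed neighbourhood of $p$.

We first choose points at which the increment is under control. Fix $\xi_0$ in the basis, and let $1\leq i<n$ and $a=f^{-1}(r(v_0+v_i))$. Choose $a^m\in S_k$ within $\kappa s/2$ of $a+3m\kappa se$ for $0\leq m\leq\ell/s$. Here $\ell>0$ is fixed and so small that all $f_k(a^m)$ lie within $\eta'r/2$ of $f(a)$. By \eqref{push} the $a^m$ form an increasing chain. Hence
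\[
\sum_m|f_k(a^{m+1})-f_k(a^m)|\leq\sum_mt'\big(f_k(a^{m+1})-f_k(a^m)\big)\leq c.
\]
So there are two consecutive points $a_i,a_i^+$ of the chain with
\begin{equation}\label{good}
|a_i^+-a_i-3\kappa se|\leq\kappa s\qquad\text{and}\qquad|f_k(a_i^+)-f_k(a_i)|\leq cs.
\end{equation}

Put $z_i=f_k(a_i)-3\kappa'\epsilon e'$. Lemma \ref{meet} gives a point $q$ near $rv_0$ with $f_k(x)\to q\to z_i$ for all $i$. Choose $y\in S_k$ with $|f_k(y)-q-3\epsilon e'|\leq\epsilon$. By \eqref{push} in $N$ we have $q\leq f_k(y)\leq f_k(a_i)$, and hence $x\leq y\leq a_i$. Next choose $y^+\in S_k$ within $s$ of $y+3se$. By \eqref{push} in $M$ we have $y\leq y^+$ and $x^+\leq y^+\leq a_i^+$.

Now let $\Delta'=f_k(y^+)-q$ and $\Delta_i=f_k(a_i^+)-z_i$. Then $q\leq q+\Delta'$, and
\[
f_k(x)+\Delta\leq q+\Delta'\leq z_i+\Delta_i.
\]
As $f_k\to f$ locally uniformly, all these increments have norm at most $\eta r$ if $s_0$ is small and $k$ is large. Lemma \ref{transport} therefore yields
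\[
\xi_0(\Delta)\leq\sigma|\Delta|+2|\Delta'|\qquad\text{and}\qquad\xi_i(\Delta')\leq\sigma|\Delta'|+2|\Delta_i|.
\]
By \eqref{good} we have $\Delta_i=O(s)$. Summing the second inequality over $i$ gives $\frac12c_0|\Delta'|\leq cs$, and so $\xi_0(\Delta)\leq\sigma|\Delta|+cs$. Summing this over the basis gives $\frac12c_0|\Delta|\leq cs$.
\end{proof}

The next lemma assembles local affine approximations into a diffeomorphism.

\begin{lemma}\label{glue}
Let $(f_k)$ approximate $f$ with mesh $\epsilon_k$, and let $\epsilon_k=o(r_k)$ and $r_k\leq\eta_k\to0$. Suppose that near each point, in fixed charts and for large $k$, every $x$ admits an affine map $A_x$ with
\[
|DA_x|+|(DA_x)^{-1}|\leq c\qquad\text{and}\qquad|f_k-A_x|=O(r_k\eta_k)\ \text{ on }S_k\cap B(x,r_k).
\]
Let $U\subseteq M$ be open and relatively compact, and let $Q'\subseteq f(U)$ be compact. Then for large $k$ there is a smooth embedding $F_k\colon U\to N$ with $Q'\subseteq F_k(U)$ and, in these charts,
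\[
F_k(x)=A_x(x)+O(r_k\eta_k)\qquad\text{and}\qquad DF_k(x)=DA_x+O(\eta_k).
\]
In particular, $d(F_k,f_k)=O(r_k\eta_k)$ on $S_k\cap U$.
\end{lemma}
\begin{proof}
We drop the index $k$ from $r$ and $\eta$. Embed $N$ in some $\R^m$, and let $\pi$ be a smooth retraction of a tubular neighbourhood onto $N$. Cover $\overline U$ by finitely many of the given neighbourhoods. As maps into $\R^m$, the $A_x$ have bounded second derivatives.

Let $c_1>0$ be small and $d(x,x')\leq2c_1r$. Then $A_x-A_{x'}=O(r\eta)$ on an $o(r)$-dense subset of a ball about $x$ of radius comparable to $r$. This difference is affine up to $O(r^2)$. So it is $O(r\eta)$ on the whole ball, and its derivative is $O(\eta)$ there.

Take a smooth partition of unity $(\chi_a)$ near $\overline U$ with bounded overlap, supported in balls of radius $c_1r$ about points $x_a$, and with $|d\chi_a|=O(1/r)$. Put $F_k=\pi(\sum_a\chi_aA_{x_a})$. Since $\sum_a\chi_aA_{x_a}-A_x=\sum_a\chi_a(A_{x_a}-A_x)$, the difference $F_k-A_x$ is $O(r\eta)$ on the ball of radius $c_1r$ about $x$, and its derivative is $O(\eta)$. This proves the estimates. It also shows that $F_k$ is an embedding on balls of radius comparable to $r$.

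If $F_k(x)=F_k(x')$, then Proposition \ref{lip} for $f_k^{-1}$ gives $d(x,x')=O(r\eta+\epsilon_k)=o(r)$, so that $x=x'$. Finally, $f^{-1}\circ F_k$ tends uniformly to the identity. Brouwer's fixed point theorem, applied on small balls, gives $Q'\subseteq F_k(U)$ for large $k$.
\end{proof}

We now bring in counting. Let $g_k\to g$ and $h_k\to h$ in bounded families of metrics on $M$ and $N$. Let $i_k$ and $j_k$ be embeddings of $P_k$ at density $\rho_k$ that are $\nu_k$-faithful on compact sets exhausting $M$ and $N$, where $\nu_k\to0$. Put $S_k=i_k(P_k)$, $T_k=j_k(P_k)$ and $f_k=j_k\circ i_k^{-1}$.

\begin{lemma}\label{conv}
The manifolds $M$ and $N$ have the same dimension $n$, and a subsequence of $(f_k)$ approximates a homeomorphism $f\colon M\to N$ with mesh $\nu_k^{1/n}$.
\end{lemma}
\begin{proof}
By \eqref{faith}, an interval with endpoints in a given compact set contains an embedded point if its volume is at least $3\nu_k$ and $k$ is large. By \eqref{freeze}, the interval $[x-se,x+se]$ has diameter $O(s)$ and contains a ball of radius comparable to $s$. So $S_k$ and $T_k$ have mesh $\nu_k^{1/\dim M}$ and $\nu_k^{1/\dim N}$.

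Let $m_k$ and $m_k'$ be $\rho_k^{-1}$ times the counting measures of $S_k$ and $T_k$. By Vitali's theorem, an open set $W\subseteq M$ is filled, up to an arbitrarily small volume, by finitely many disjoint $g$-intervals. By Lemma \ref{limit}, the $g_k$-intervals with the same endpoints are eventually disjoint and contained in $W$, and their volumes converge. Hence $\liminf m_k(W)\geq\vol_g(W)$. Moreover, $m_k(M)\to\vol_g(M)$ by \eqref{faith} and (B3). Thus $m_k\to\vol_g$ weakly and $(m_k)$ is tight. The same holds for $m_k'$.

Suppose that $x_k\in S_k$ and $x_k\to x$. The numbers $m_k'(J^\pm(f_k(x_k)))=m_k(J^\pm(x_k))$ are bounded away from zero. By tightness, both sets $J^\pm(f_k(x_k))$ meet a fixed compact set. So $(f_k(x_k))$ is bounded by (B2).

Suppose in addition that $x_k'\in S_k$ and $x_k'\to x$, and that $f_k(x_k)\to y$ and $f_k(x_k')\to y'$. By Lemma \ref{limit}, the set $J^+(x_k)\setminus J^+(x_k')$ eventually misses each compact set that is disjoint from the closed null set $J^+(x)\setminus I^+(x)$. Its $m_k$-measure therefore tends to zero, and so does the $m_k'$-measure of $J^+(f_k(x_k))\setminus J^+(f_k(x_k'))$. The latter set eventually contains each compact subset of the open set $I^+(y)\setminus J^+(y')$, which must consequently be empty. This gives $y'\leq y$, and by symmetry $y=y'$.

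Both conclusions also hold for $f_k^{-1}$. Pass to a subsequence along which the graphs of $f_k$ converge in the sense of Kuratowski. By what we have shown, the limit is the graph of a bijection $f$, and $x_k\to x$ if and only if $f_k(x_k)\to f(x)$. A diagonal argument shows that $f$ and $f^{-1}$ are continuous. In particular, the dimensions agree.
\end{proof}

It remains to measure proper times by counting, an idea that goes back to Myrheim \cite{My}.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem is false. Then there are counterexamples with $\nu_k\to0$, with $c_k\to\infty$, and with compact sets exhausting $M$ and $N$. After passing to a subsequence we are in the setting of Lemma \ref{conv}. Put $r=\nu_k^{1/(n+2)}$, so that the mesh $\nu_k^{1/n}$ is $o(r)$. We verify the hypothesis of Lemma \ref{glue} with $r_k=\eta_k=r$.

Work in charts centred at $p$ and $f(p)$. Let $x_0$ be near $p$, and let $y_0$ be the image of a point of $S_k$ nearest to $x_0$. Let $G$ and $H$ be the constant forms $g_k(x_0)$ and $h_k(y_0)$. Define $V_G(z)=|G(z,z)|^{n/2}$ on the future cone of $G$ and $V_G(z)=0$ elsewhere, and define $V_H$ likewise. An interval $[0,z]$ for $G$ has volume $\omega_nV_G(z)$, where $\omega_n$ depends only on $n$.

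Let $a,b\in S_k$ be at distance $O(r)$ from $x_0$. By \eqref{freeze}, $[a,b]$ lies between the $G$-intervals $[a+cr^2e,b-cr^2e]$ and $[a-cr^2e,b+cr^2e]$. The volume densities of $g_k$ and $G$ differ by $O(r)$ there. Hence
\[
\vol_{g_k}[a,b]=\omega_nV_G(b-a)+O(r^{n+1}).
\]
By Proposition \ref{lip}, $f_k(a)$ and $f_k(b)$ are at distance $O(r)$ from $y_0$, so the analogous formula holds in $N$. The two intervals contain equally many embedded points. By \eqref{faith} their volumes differ by $O(\sqrt{\nu_kr^n}+\nu_k)=O(r^{n+1})$. If $V_G(b-a)\geq r^n$, we conclude that
\begin{equation}\label{tau}
H\big(f_k(b)-f_k(a),f_k(b)-f_k(a)\big)=G(b-a,b-a)+O(r^3).
\end{equation}

Fix affinely independent $b_0,\ldots,b_n\in\R^n$ such that $V_{g(p)}\geq2$ at all vectors $b_l-b_i$ with $i<l$, and at all vectors $z-b_i$ with $z\in B_1$. They are obtained by perturbing widely spaced points on a timelike line. Choose $a_i\in S_k$ with $a_i=x_0+rb_i+o(r)$. Let $A$ be the affine map with $A(a_i)=f_k(a_i)$ for all $i$, and let $L=DA$. By Proposition \ref{lip}, $L$ is bounded.

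Let $x\in S_k\cap B(x_0,r)$ or $x\in\{a_0,\ldots,a_n\}$. Polarising \eqref{tau} gives
\[
H\big(L(a_i-a_0),f_k(x)-f_k(a_0)\big)=G(a_i-a_0,x-a_0)+O(r^3)\qquad(1\leq i\leq n).
\]
Taking $x=a_l$ we get $L^*H=G+O(r)$, so $L^{-1}$ is bounded as well. For general $x$ it follows that $H(L(a_i-a_0),f_k(x)-A(x))=O(r^3)$ for all $i$. Therefore $f_k(x)-A(x)=O(r^2)$.

Now apply Lemma \ref{glue} with $U\supseteq Q\cup f^{-1}(Q')$. We obtain embeddings $F_k$ with $Q'\subseteq F_k(U)$ and $d(F_k,f_k)=O(r^2)$. Moreover, $DF_k(x_0)=L+O(r)$ and $F_k(x_0)=y_0+O(r)$, so that $F_k^*h_k-g_k=O(r)$. This contradicts $c_k\to\infty$.
\end{proof}

\section{Poisson sprinklings}
In this section we check that random samples are faithful, and we use them to show that the rate in Theorem \ref{main} cannot be improved.

\begin{proposition}\label{poisson}
Let $g$ be a locally Lipschitz, globally hyperbolic metric of finite volume on $M$, and let $Q\subseteq M$ be compact. There is $c>0$ such that, for large $\rho$, the Poisson process of intensity $\rho\vol_g$ is $(c\rho^{-1}\log\rho)$-faithful on $Q$ at density $\rho$ with probability at least $1-1/\rho$.
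\end{proposition}
\begin{proof}
Let $\Phi_s$ be the local flow of a smooth future timelike vector field. By (B2), a causal curve between points of a given compact set splits into a bounded number of short pieces. Apply \eqref{push} to these pieces, in charts in which the vector field is constant. We find that $x\leq z$ and $d(x,x')\leq s$ imply $x'\leq\Phi_{cs}(z)$. So if $d(x,x')\leq s$, then $J^+(x)\setminus J^+(x')$ has volume $O(s)$ inside a given compact set. The same holds for pasts.

Consequently, each interval with endpoints in $Q$ lies between two intervals whose endpoints belong to a $\rho^{-1}$-net of a neighbourhood of $Q$, and whose volumes differ by $O(\rho^{-1})$. There are $O(\rho^{2n})$ such intervals. A Poisson variable $X$ with mean $\mu$ satisfies $\mathbb P(|X-\mu|>\sqrt{2\mu u}+u)\leq2e^{-u}$. Take $u=(2n+2)\log\rho$, and apply the union bound to these intervals and to $M$.
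\end{proof}

So if a sprinkling of density $\rho$ embeds with comparable faithfulness in a second spacetime, Theorem \ref{main} gives an error $O((\rho^{-1}\log\rho)^{1/(n+2)})$. For the lower bound we use a bump of the kind that is familiar from density estimation.

\begin{proposition}\label{sharp}
Let $M$ be an open diamond in $n$-dimensional Minkowski space, with flat metric $h$. There are a bounded family $\mathcal G\ni h$, an open ball $U$ with compact closure in $M$, and $c'>0$ with the following property. For each compact $Q_1\subseteq M$ and all small $\nu$ there are $g\in\mathcal G$ and a finite partially ordered set that embeds $\nu$-faithfully on $Q_1$ in both $(M,g)$ and $(M,h)$, at the same density, while
\[
\sup_U|F^*h-g|\geq c'\nu^{1/(n+2)}\qquad\text{for every smooth embedding }F\colon U\to M.
\]
\end{proposition}
\begin{proof}
Let $U$ be a small ball about the centre $0$ of $M$. Let $\mathcal G$ consist of the metrics $(1-\psi)^{2/n}h$, where $0\leq\psi\leq\frac12$ is $1$-Lipschitz and supported in $\overline U$. Let $e_0$ be the unit time vector. Fix a non-zero Lipschitz function $\psi_0\geq0$ that is supported in $[0,e_0]$ and vanishes on the time axis. Put $r=\nu^{1/(n+2)}$ and $\psi(z)=\alpha r\psi_0(z/r)$, where $\alpha>0$ is a small constant, and let $g$ be the corresponding metric.

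The metrics $g$ and $h$ have the same order, and for every Borel set $D$
\[
|\vol_g(D)-\vol_h(D)|\leq c\alpha r\min\{\vol_h(D),r^n\}\leq c\alpha\sqrt{\nu\vol_h(D)}.
\]
So for small $\alpha$, a set that is $\nu/9$-faithful for $h$ is $\nu$-faithful for $g$. Such sets exist by Proposition \ref{poisson}.

Suppose that $|F^*h-g|\leq\delta$ on $U$, with $\delta$ small. After a time reflection we may assume that $F$ preserves the time orientation. The segment from $0$ to $re_0$ has $g$-length $r$. Hence the interval $D=[F(0),F(re_0)]$ has volume at least $\omega_nr^n(1-c\delta)$.

A causal curve from $F(0)$ to $F(re_0)$ that lies in $F(U)$ is the image of a curve in the compact diamond $D^+=[-c\delta re_0,(1+c\delta)re_0]$. The causal curves between these two points, parametrised by time, form a convex set. Those that lie in $F(U)$ form a non-empty subset, which is open and, by the previous remark, closed. Thus $D\subseteq F(D^+)$, and
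\[
\omega_nr^n(1-c\delta)\leq(1+c\delta)\vol_g(D^+)\leq\omega_nr^n(1+c\delta)-\alpha r^{n+1}\int\psi_0.
\]
This gives $\delta\geq c'r$.
\end{proof}

\section{Order-isomorphisms without counting}
In this section we return to the general cone structures of Section 3 and ask what the order of a sample determines on its own. The cones may be polyhedral, for example, so there is no geodesic flow to work with. Without counting we do not have Lemma \ref{conv}, and we assume convergence instead.

\begin{theorem}\label{order}
Let $C^k\to C$ and $K^k\to K$ in bounded families of cone structures on $M$ and $N$, where all cones of $C$ and $K$ are engaged. Suppose that $(f_k)$ approximates $f$ with mesh $\epsilon_k$. Then $f$ is a $C^1$-diffeomorphism that maps $C$ to $K$. Moreover, if $0<\gamma<\frac12$ and $U\subseteq M$ is open and relatively compact, then for large $k$ there are smooth embeddings $F_k\colon U\to N$ with
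\[
d(F_k,f_k)=O(\epsilon_k)\ \text{ on }S_k\cap U,\qquad d_H\big(dF_k(C^k_x),K^k_{F_k(x)}\big)=O(\epsilon_k^\gamma)\ \text{ for }x\in U.
\]
\end{theorem}

We will use the following finite dimensional case of \cite[Theorem 1.1]{LGI}, which goes back to \cite{A}: \emph{if $C$ and $K$ are cones in $\R^n$ and $C$ is engaged, then every order-isomorphism $(\R^n,C)\to(\R^n,K)$ is affine.} We also need a second consequence of engaged rays.

\begin{lemma}\label{span}
An engaged cone $C$ has finitely many smooth points $v_j$, with normals $\xi_j$, such that $\{\xi_j\colon v_j\notin L\}$ spans the dual space for every proper subspace $L$.
\end{lemma}
\begin{proof}
By compactness it suffices to find, for each vector $a\neq0$ and functional $\zeta\neq0$, a smooth point $v$ whose normal $\xi$ satisfies $\xi(a)\zeta(v)\neq0$. Suppose that there is none. Let $E$ be the relatively open set of those $v\in\partial C$ for which $v+\R a$ meets $\inte C$. Normals at points of $E$ do not vanish at $a$. So $\zeta$ vanishes at the smooth points of $E$, and hence on $E$.

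Every line $x+\R a$ with $x\in\inte C$ meets $E$. It follows that $\zeta(a)\neq0$, and that each such line meets $C$ in a half-line. After rescaling we have $a\in C$ and $\zeta(a)=1$. Then $\zeta(x)>0$ and $x-\zeta(x)a\in C$ for all $x\in\inte C$. This gives \eqref{split}, a contradiction.
\end{proof}

The next lemma is an improvement of flatness in the style of De Giorgi and Campanato. Inequality \eqref{par} in its proof plays the role of the parallelogram identity in \cite{NS,LGI}.

\begin{lemma}\label{flat}
Let $C$ be an engaged cone and $0<\beta<1$. There are $\theta\in(0,\frac14)$ and $\lambda_0,c>0$ with the following property. Let $C'$ and $K'$ be cones within $\lambda_0$ of $C$, and let $\phi\colon B_1\to\R^n$ be continuous with
\[
\dist(\phi(y)-\phi(x),\partial K')\leq\delta\qquad\text{whenever }y-x\in\partial C'.
\]
If $|\phi-A|\leq\lambda\leq\lambda_0$ on $B_1$ for an affine map $A$ with $|DA-I|\leq\lambda_0$, then there is an affine map $A'$ with $|\phi-A'|\leq\frac12\theta^{1+\beta}\lambda+c\delta$ on $B_\theta$.
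\end{lemma}
\begin{proof}
We may assume that $\delta\leq\lambda$, as otherwise $A'=A$ works. Take $v_j$ and $\xi_j$ from Lemma \ref{span}, scaled so that $|v_j|=1/(10n)$. Let $v_j'\in\partial C'$ be nearest to $v_j$. Put $w=\phi-A$, and let $0<\sigma<1$.

If $\lambda_0$ is small, then the unit supporting functionals of $K'$ at boundary points near $\{sv_j\colon1\leq s\leq2\}$ are within $\sigma$ of $\xi_j$, because $v_j$ is smooth. So any two such points $z,z'$ satisfy $|\xi_j(z-z')|\leq\sigma|z-z'|$. For $x\in B_{3/4}$ and $1\leq s\leq2$, the vectors $\phi(x+sv_j')-\phi(x)$ and $\phi(x)-\phi(x-sv_j')$ are within $\delta$ of two such points. Therefore
\begin{equation}\label{par}
\big|\xi_j\big(w(x+sv_j')-2w(x)+w(x-sv_j')\big)\big|\leq4\sigma\lambda+4\delta.
\end{equation}

Fix a smooth even probability density $\chi$ supported in $\{1\leq|s|\leq2\}$, and let $\mu_jw(x)=\int w(x+sv_j')\chi(s)\,ds$. By \eqref{par} we have $\xi_j(w)=\xi_j(\mu_jw)+O(\sigma\lambda+\delta)$. For a proper subspace $L$, Lemma \ref{span} gives vectors $a_j$ with $I=\sum_{v_j\notin L}a_j\otimes\xi_j$, and hence
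\[
w=\sum_{v_j\notin L}a_j\,\xi_j(\mu_jw)+O(\sigma\lambda+\delta)\qquad\text{on }B_{3/4}.
\]
Apply this $n$ times. In each term and at each stage, let $L$ be the span of the $v_j$ that have already been used. On $B_{1/4}$ we find that $w$ equals, up to $O(\sigma\lambda+\delta)$, a finite sum $\tilde w$ of fixed matrices applied to functions $\mu_{j_1}\cdots\mu_{j_n}w$, where $v_{j_1},\ldots,v_{j_n}$ is a basis.

For small $\lambda_0$ each of these products is a convolution with a smooth kernel whose $C^2$-norm is bounded in terms of $C$. So $|D^2\tilde w|\leq c_1\lambda$. Let $A'$ be the sum of $A$ and the first order Taylor polynomial of $\tilde w$ at $0$. Then $|\phi-A'|\leq c_2(\theta^2\lambda+\sigma\lambda+\delta)$ on $B_\theta$, where $c_2$ depends only on $C$. Now choose $\theta$ with $4c_2\theta^2\leq\theta^{1+\beta}$, then $\sigma=\theta^2$, and finally $\lambda_0$.
\end{proof}

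\begin{proof}[Proof of Theorem \ref{order}]
Put $\beta=\gamma/(1-\gamma)$ and $\epsilon=\epsilon_k$, and work in charts centred at $p$ and $f(p)$. By Proposition \ref{lip}, $f$ is bi-Lipschitz near $p$. By Lemma \ref{limit}, $x\ll y$ implies $f(x)\leq f(y)$, and similarly for $f^{-1}$. So along a sequence $r\to0$ the maps $z\mapsto f(rz)/r$ converge locally uniformly to a bi-Lipschitz bijection of $\R^n$. By \eqref{freeze} it is an order-isomorphism from $C_p$ to $K_{f(p)}$, and hence it is linear. After a linear change of coordinates it is the identity, and $K_{f(p)}=C_p$.

By Proposition \ref{lip}, the restrictions of $f_k$ to maximal $\epsilon$-separated subsets of $S_k$ are equi-Lipschitz near $p$. Extending them, we get equi-Lipschitz maps $\phi=\phi_k$ with $\phi-f_k=O(\epsilon)$ on $S_k$. Let $x_0$ be near $p$, and put $C'=C^k_{x_0}$ and $K'=K^k_{\phi(x_0)}$. We claim that for small $r\geq\epsilon^{1/(1+\beta)}$ and $x,y\in B(x_0,r)$,
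\begin{equation}\label{null}
\begin{aligned}
y-x\in C'&\ \Longrightarrow\ \dist(\phi(y)-\phi(x),K')\leq cr^{1+\beta},\\
y-x\notin\inte C'&\ \Longrightarrow\ \dist(\phi(y)-\phi(x),\R^n\setminus K')\leq cr^{1+\beta}.
\end{aligned}
\end{equation}
To see this, choose $x',y^\pm\in S_k$ within $O(\epsilon)$ of $x$ and $y\pm c_1r^{1+\beta}e$, where $c_1$ is a large constant. By \eqref{freeze} we have $x'\leq y^+$ in the first case and $x'\not\leq y^-$ in the second. The same relations hold for the images under $f_k$. Now \eqref{freeze} in $N$ and the Lipschitz bound for $\phi$ give \eqref{null}.

Let $\lambda_*>0$ be small. There are arbitrarily small $r_0$ such that $|\phi-\mathrm{id}|\leq\lambda_*r_0$ on $B_{2r_0}$ for all large $k$. For $x_0\in B_{r_0}$ we apply Lemma \ref{flat}, with the cone $C_p$, on the rescaled balls $B(x_0,r_m)$, where $r_m=\theta^mr_0\geq\epsilon^{1/(1+\beta)}$. By \eqref{null} we can take $\delta=cr_m^\beta$. Starting from $A_0=\mathrm{id}$, we obtain affine maps $A_m$ with $|\phi-A_m|\leq\tau_mr_m$ on $B(x_0,r_m)$, where
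\[
\tau_0=\lambda_*,\qquad\tau_{m+1}=\tfrac12\theta^\beta\tau_m+cr_m^\beta,\qquad|DA_{m+1}-DA_m|\leq c(\tau_m+\tau_{m+1}).
\]
Thus $\tau_m\leq c(\lambda_*+r_0^\beta)\theta^{m\beta}$. If $\lambda_*$ and $r_0$ are small enough and $k$ is large, the smallness hypotheses of Lemma \ref{flat} hold at every step.

Fix such $\lambda_*$ and $r_0$. For each $r\in[\epsilon^{1/(1+\beta)},r_0]$ we now have an affine map $A$, with $DA$ close to $I$, such that
\begin{equation}\label{camp}
|\phi-A|=O(r^{1+\beta})\ \text{ on }B(x_0,r)\qquad\text{and}\qquad d_H(DA(C'),K')=O(r^\beta).
\end{equation}
The second estimate follows from the first one and \eqref{null}.

Let $k\to\infty$ with $r$ fixed. Then \eqref{camp} holds for $f$ at all $x_0\in B_{r_0}$ and all scales $r\leq r_0$. By Campanato's criterion $f$ is of class $C^{1,\beta}$ near $p$. Its derivative is invertible and maps $C_{x_0}$ onto $K_{f(x_0)}$. Finally, take $r_k=\epsilon_k^{1/(1+\beta)}$ and $\eta_k=r_k^\beta=\epsilon_k^\gamma$, so that $r_k\eta_k=\epsilon_k$. Then \eqref{camp} and Lemma \ref{glue} give the required embeddings.
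\end{proof}

We finish with an example that shows the role of engaged rays in Theorem \ref{order}. Let $M=N=\R^n$ carry a constant cone of the form \eqref{split}, and let $f(sa+y)=s^3a+y$ for $s\in\R$ and $y\in\ker\zeta$. Then $f$ is a homeomorphism and an order-isomorphism, so the constant sequence $f_k=f$ approximates it with any mesh. It is, however, not a diffeomorphism.

\end{document}
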